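\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\GG}{{\mathcal G}}

\begin{document}

\title[Non-linearizable parameters]
{The Hausdorff dimension of the non-linearizable parameters
in families of circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $r>2$. It is shown that in any monotone $C^r$ family of circle
diffeomorphisms, the parameters at which there is neither a periodic
point nor a $C^1$ linearization form a set of Hausdorff dimension at most
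$4/(2r+1)$. For a generic $f$ this value is attained in the family $f+t$,
already by the parameters at which the invariant measure is singular.
\end{abstract}

\maketitle

\section{Introduction}

Let $F^r$ be the space of the lifts to $\R$ of the orientation preserving
$C^r$ diffeomorphisms of $S^1=\R/\Z$, where $C^r$ means the H\"older class
if $r$ is not an integer. A {\em monotone $C^r$ family} is a $C^r$ function
$(t,x)\mapsto f_t(x)$, with $t$ in an open interval, such that $f_t\in F^r$
and $\partial_tf_t>0$. The basic example is $f_t=f+t$. Write $\rho(t)$ for
the rotation number of $f_t$. If $r\geq2$ and $\rho(t)$ is irrational, then
$f_t$ is conjugate to a rotation by a homeomorphism $h_t$, and $\mu_t=dh_t$
is its unique invariant probability measure. Put
\begin{align*}
E&=\{t\mid\rho(t)\notin\Q,\ h_t\text{ is not a $C^1$ diffeomorphism}\},\\
S&=\{t\mid\rho(t)\notin\Q,\ \mu_t\text{ is singular}\}\subset E.
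\end{align*}
The question of the size of these sets goes back to V. I. Arnold \cite{A}.

From the point of view of Baire category, singular measures abound. After
the work of M. R. Herman \cite{H2} and V. Sadovskaya \cite{S},
S. Matsumoto \cite{M1} proved that a generic $C^\infty$ diffeomorphism with
a given Liouville rotation number even has an invariant measure of dimension
zero.

From the metric point of view they are rare. For the families $f+t$ with
$r\geq3$, Herman \cite{H1,H2} showed that the linearizable parameters have
positive measure, and M. Tsujii \cite{T} that $E$ is a null set.
J. Graczyk \cite{G} showed that $\dim_HE=0$ if $r=\infty$; another proof was
given by Matsumoto \cite{M2}.

For finite $r>2$, this line of argument runs as follows. By Y. Katznelson and
D. Ornstein \cite{KO} (see also \cite{Y,KT}), $h_t$ is a $C^1$
diffeomorphism if $\abs{\rho(t)-p/q}\geq cq^{-\beta}$ for some $c>0$,
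some $\beta<r$ and all $p/q$. The numbers which fail this condition form a set
of dimension $2/r$, by the Jarn\'\i k--Besicovitch theorem. A lower bound for
the slope of $\rho$ then gives $\dim_HE\leq2/r$. As far as we know, this is
the best bound available.

The exponent in the arithmetic condition cannot be improved, and so one might
expect $2/r$ to be the true value. Our aim is to determine the true value,
which turns out to be smaller.

\begin{Theorem}\label{t1}
Let $r>2$. For any monotone $C^r$ family we have
$$\dim_HE\leq\frac4{2r+1}.$$
\end{Theorem}

Let $F^r_0$ be the closure of $F^\infty$ in $F^r$. It is a Baire space, and
equals $F^r$ if $r$ is an integer.

\begin{Theorem}\label{t2}
Let $r>2$. There is a residual subset of $F^r_0$ such that for any $f$ in
it, the family $f+t$ satisfies
$$\dim_H(S\cap W)=\dim_H(E\cap W)=\frac4{2r+1}$$
for any interval $W$ on which $\rho$ is not constant.
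\end{Theorem}

Here is a heuristic explanation of the exponent. A single interval
$\rho^{-1}(p/q)$ can be as long as $q^{-r}$, and this accounts for the
arithmetic condition. But in one family the resonances cannot all be that
strong: in quadratic mean the length is at most about $q^{-r-1/2}$. Near the
rotations this is, to first order, the Parseval identity. Far from the
rotations the linearizing coordinate changes with $t$, and there is no Fourier
basis to use. As a substitute we prove a large sieve inequality for the almost
invariant functions of the maps $f_t$ (Proposition \ref{p-sieve}).

The estimates of Sect.\ 2 follow the scheme of J.-C. Yoccoz \cite{Y}. The large
sieve is proved in Sect.\ 3 and Theorem \ref{t1} in Sect.\ 4. Theorem
\ref{t2} occupies Sects.\ 5 and 6. We do not treat $r\leq2$, nor
linearizations of class higher than $C^1$.

\section{Preliminaries}

2.1. \ \ For an irrational $\alpha=[a_0;a_1,a_2,\dots]$ with convergents
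$p_n/q_n$, put $\beta_n=\abs{q_n\alpha-p_n}$. Then
$$(2q_n)^{-1}<\beta_{n-1}<q_n^{-1},\qquad
a_{n+1}<\beta_{n-1}/\beta_n<a_{n+1}+1.$$
A {\em word} is a finite sequence $w=(a_1,\dots,a_n)$ of positive integers,
and we write $q(w)=q_n$. We have $q(w)q(w')\leq q(ww')\leq2q(w)q(w')$. The map
of $(0,1)$ which prefixes $w$ to the expansion has derivative comparable to
$q(w)^{-2}$ in modulus. Its image is an open interval, denoted by $[w]$.

\bigskip
2.2. \ \ Fix $r>2$ and put $\delta=\min\{r-2,1\}$. In this section
$f\in F^r$ has irrational rotation number $\alpha$ and invariant measure
$\mu$, and $\varphi=\log Df$. The sup norm is denoted by $\norm\cdot$. The
positive constants $c,C$, those implied by $O$ and $\asymp$, and the meaning
of ``$n$ is large'' depend only on $r$, on a bound for the $C^{r-1}$ norm of
$\varphi$, and on the number $\eta$ of Paragraph 2.3. Define
$$m_n(x)=\abs{f^{q_n}(x)-x-p_n},\qquad M_n=\norm{m_n},\qquad
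X_n=m_n/\beta_n,\qquad\theta_n=M_{n-1}^{\delta/2}.$$
When $n$ is fixed we abbreviate
$$q=q_n,\quad m=m_{n-1},\quad M=M_{n-1},\quad\theta=\theta_n,\quad R=m_n/m.$$

We use the following facts of the Denjoy theory (\cite{H2,Y,KT}). We have
$\int m_n\,d\mu=\beta_n$. The sequence $M_n$ is nonincreasing and tends to
zero exponentially fast, uniformly in $f$. Let $J(x)$ be the interval with
endpoints $f^{\pm q_{n-1}}(x)\mp p_{n-1}$. The arcs $f^jJ(x)$, $0\leq j<q$,
cover $S^1$, while the corresponding images of either of the two parts into
which $x$ divides $J(x)$ have disjoint interiors. For $y\in J(x)$ and
$0\leq j\leq2q$,
\begin{equation}\label{e-den}
\sum_{i<q}m(f^ix)\leq1,\qquad m(y)\asymp m(x),\qquad
Df^j(y)\asymp\frac{m(f^jx)}{m(x)}.
\end{equation}
It follows, by the Schwarz inequality for the last step, that for any $x$
\begin{equation}\label{e-T}
T_n:=\int_{S^1}\frac{dx}{m^2}\asymp\sum_{j<q}\frac1{m(f^jx)}\geq q^2.
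\end{equation}

Fix a rapidly decreasing real function $\chi_0$ whose Fourier transform is $1$
near the origin. For $K\geq1$ let $\varphi_K$ be the convolution of $\varphi$
with $K\chi_0(K\,\cdot)$, and let $u_K=\varphi-\varphi_K$. Then
$\norm{D\varphi_K}\leq C$, and for $a\geq0$
\begin{equation}\label{e-sm}
\norm{u_K}\leq CK^{1-r},\qquad\norm{Du_K}\leq CK^{2-r},\qquad
\norm{D^{a+2}\varphi_K}\leq C_aK^{a+1-\delta}.
\end{equation}

For $r\geq3$ the next lemma is in \cite{Y}. We adapt the proof given there.

\begin{lemma}\label{l-yoc}
We have $\abs{D\log Df^j}\leq C\theta/m$ for $0\leq j\leq q$, and
$\norm{\log Df^j}\leq C\theta$ for $j=q_{n-1}$ and $j=q_n$.
\end{lemma}

{\sc Proof}. Let $\psi=D\varphi_{1/M}$ and
$Y_j=\sum_{i<j}(\psi\circ f^i)Df^i$ for $j\leq2q$. By (\ref{e-den}) and
(\ref{e-sm}),
$$Y_j=D\log Df^j+O(M^\delta/m),\qquad\sum_{i<j}(Df^i)^2\leq CM/m^2.$$
Differentiating $Y_j$ we get
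$$DY_j=\sum_{i<j}(Y_{i+1}-Y_i)Y_i+O(M^\delta/m^2)
=\tfrac12Y_j^2+O(M^\delta/m^2).$$
Evaluation at a maximum point of $\abs{Y_j}$ gives
$\norm{Y_j}\leq C\theta/\min m$. Hence the first assertion holds on $J(z)$,
where $z$ is a minimum point of $m$, even for $j\leq2q$. Any point of $S^1$ is
$f^iy$ with $y\in J(z)$ and $i<q$, and
$$(D\log Df^j)(f^iy)\,Df^i(y)=D\log Df^{i+j}(y)-D\log Df^i(y).$$
By (\ref{e-den}) this proves the first assertion everywhere.

For the second, take $z$ with $Df^j(z)=1$. Then $\log Df^j=O(\theta)$ on
$J(z)$, and for $y\in J(z)$ and $i<q$
$$\log Df^j(f^iy)-\log Df^j(y)=\log Df^i(f^jy)-\log Df^i(y)=O(\theta).$$
\qed

\medskip
Consequently for $n$ large, $\abs{y-x}\leq5m(x)$ and $0\leq j\leq q$,
\begin{equation}\label{e-aff}
\frac{m(y)}{m(x)},\quad\frac{Df^j(y)\,m(x)}{m(f^jx)},\quad
\frac{R(f^jx)}{R(x)}\quad\text{are all }1+O(\theta).
\end{equation}

\medskip
2.3. \ \ Fix $0<\eta\leq\delta/2$ and an integer $k\geq r/\eta$. With
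$\ell=m(0)$ put
$$v(y)=\ell^{-1}\bigl(f^q(\ell y)-\ell y-p_n\bigr).$$
Let $\varepsilon_n$ be the distance in $C^0[-3,3]$ from $v$ to the space of
the polynomials of degree at most $k$. This number measures the strength of
the resonance $p_n/q_n$. The following is a variant of the main estimate of
\cite{Y}.

\begin{lemma}\label{l-step}
For $n$ large, $X_n=X_{n-1}\bigl(1+O(\theta_n+a_{n+1}\varepsilon_n)\bigr)$.
If $\sum a_{n+1}\varepsilon_n<\infty$, then $f$ is $C^1$ conjugate to a
rotation.
\end{lemma}

{\sc Proof}. Let $P$ be a polynomial nearest to $v$, and take norms on
$[-3,3]$. The map $A(y)=\ell^{-1}(f^{q_{n-1}}(\ell y)-p_{n-1})$ commutes with
$y+v(y)$ and has derivative $1+O(\theta)$. Thus
$v\circ A=v\cdot(1+O(\theta))$. Since $A(y)=y\pm1+O(\theta)$, we get
$$P(y\pm1)-P(y)=O(\theta\norm P+\varepsilon_n),\qquad\abs y\leq1.$$
On the polynomials of degree at most $k$, this difference operator annihilates
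only the constants. Therefore
$\norm{P-P(0)}\leq C(\theta\norm P+\varepsilon_n)$, and
$v=v(0)(1+O(\theta))+O(\varepsilon_n)$ on $[-3,3]$. By (\ref{e-aff}),
$$R=R(0)(1+O(\theta))+O(\varepsilon_n)$$
holds on $J(0)$, and then on all of $S^1$. But $R$ takes the value
$\beta_n/\beta_{n-1}$, the ratio of the $\mu$-integrals of $m_n$ and $m$. The
first assertion follows.

If the series converges, then $X_n$ converges uniformly to a positive function
$X$. Since $m_n\circ f/m_n\to Df$, we have $X\circ f=X\,Df$. That is, $dx/X$ is
invariant. \qed

\bigskip
2.4. \ \ Next we express $\varepsilon_n$ as a pairing of the high frequencies
of $\varphi$ with an almost invariant function.

\begin{lemma}\label{l-pair}
Let $n$ be large and $1/4\leq KM^{1-\eta}\leq4$. There is a Lipschitz function
$e$ on $S^1$ such that
\begin{gather}
\norm e\leq C,\qquad\int\abs{D(e\circ f-e)}\leq C,\qquad
\int\abs{De}^2\leq CT_n,\label{e-e}\\
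\varepsilon_n\leq C\Bigl|\int u_K\,De\Bigr|+CMK^{2-r}.\label{e-pair}
\end{gather}
In particular $\varepsilon_n\leq CM^{(1-\eta)(r-2)}$.
\end{lemma}

{\sc Proof}. Write $u=u_K$ and $\vartheta=M^\eta$. Notice that $KM$,
$K^{-\delta}$, $K^{2-r}$ and $\theta$ are all $O(\vartheta)$.

Let $I_j=f^j[-3\ell,3\ell]$, let $\ell_j$ be its length, and let
$\iota_j:[0,1]\to I_j$ be the increasing affine map. The arcs $I_j$,
$0\leq j<q$, cover $S^1$ with bounded multiplicity, and
$\ell_j\asymp m(f^j0)$. Put $\kappa_j=\iota_{j+1}^{-1}f\iota_j$, so that
$D\log D\kappa_j=\ell_jD\varphi\circ\iota_j$. Let $\tilde\kappa_j$ be the
increasing diffeomorphism of $[0,1]$ with
$D\log D\tilde\kappa_j=\ell_jD\varphi_K\circ\iota_j$. Put
$$g_j=\kappa_{j-1}\cdots\kappa_0,\qquad
\tilde g_j=\tilde\kappa_{j-1}\cdots\tilde\kappa_0,\qquad
\gamma_j=\kappa_j-\tilde\kappa_j.$$
Both $D\kappa_j$ and $D\tilde\kappa_j$ are $1+O(\ell_j)$, and their difference
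is $O(\ell_jK^{2-r})$. Hence
\begin{equation}\label{e-gam}
D^2\gamma_j=\ell_jDu\circ\iota_j+O(\ell_j^2K^{2-r}).
\end{equation}
For $z\in[0,1]$ put $z_j=g_j(z)$ and $d_j=z_j-\tilde g_j(z)$. Then
\begin{equation}\label{e-d}
d_{j+1}=\lambda_jd_j+\gamma_j(z_j),
\end{equation}
where $\lambda_j=1+O(\ell_j)$ is a value of $D\tilde\kappa_j$. Since
$\sum\ell_j\leq C$, we get $\norm{g_j-\tilde g_j}\leq CK^{2-r}$. The chain rule
then gives $\norm{Dg_j-D\tilde g_j}\leq CK^{2-r}$ for $j\leq q$.

First we show that $\tilde g_q$ is very near to a polynomial. Compare
$$N_j:=D\log D\tilde g_j
=\sum_{i<j}\ell_i\,(D\varphi_K\circ\iota_i\circ\tilde g_i)\,D\tilde g_i$$
with the analogous sum for $g_j$, which is $O(\theta)$ by Lemma \ref{l-yoc}. As
$D\varphi$ is $\delta$-H\"older, the difference is $O(K^{2-r}+M^\delta)$. Thus
$\norm{N_j}\leq C\vartheta$. The chain rule for the Schwarzian derivative
$\mathcal S$ reads
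$$DN_j=\tfrac12N_j^2+\sum_{i<j}(\mathcal S\tilde\kappa_i\circ\tilde g_i)
(D\tilde g_i)^2,$$
and (\ref{e-sm}) gives
$$\norm{D^a\mathcal S\tilde\kappa_i}\leq C\ell_i^{a+2}K^{a+1-\delta}
\leq C\ell_i\vartheta^{a+2},\qquad0\leq a\leq k.$$
Assume $\norm{D^bN_j}\leq C\vartheta^{b+1}$ for all $b\leq a$ and $j\leq q$.
Then $\norm{D^{b+1}\tilde g_j}\leq C\vartheta^b$ for $b\leq a+1$, and the
Fa\`a di Bruno formula yields $\norm{D^{a+1}N_j}\leq C\vartheta^{a+2}$. By
induction
$$\norm{D^{k+1}\tilde g_q}\leq C\vartheta^k\leq CMK^{2-r}.$$
Up to an affine change of variable, $v$ is $(\ell_q/\ell)g_q$ plus an affine
function. So the Taylor formula shows
$\varepsilon_n\leq C\norm{g_q-\tilde g_q}+CMK^{2-r}$.

Now choose $z$ so that $\abs{d_q}$ is maximal. By (\ref{e-d}),
$d_q=\sum_{j<q}c_j\gamma_j(z_j)$, where $c_j=\lambda_{j+1}\cdots\lambda_{q-1}$
is bounded and $c_{j+1}-c_j=O(\ell_j)$. With the Green function
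$\Gamma(z,w)=\min\{z,w\}-zw$ we have
$\gamma_j(z)=-\int_0^1\Gamma(z,w)D^2\gamma_j(w)\,dw$. Let $e_j$ be
$c_j\Gamma(z_j,\iota_j^{-1}(\cdot))$ on the arc $I_j$ and zero elsewhere, and
put $e=\sum_{j<q}e_j$. Then (\ref{e-gam}) gives
$$d_q=-\int e\,Du+O(MK^{2-r}),$$
which proves (\ref{e-pair}).

The first and the third inequalities of (\ref{e-e}) follow from the bounded
multiplicity and (\ref{e-T}). For the second, notice that the derivative of
$(e_{j+1}\circ f-e_j)\circ\iota_j$ at $w$ is
$$c_{j+1}(1_{w<z_j}-z_{j+1})D\kappa_j(w)-c_j(1_{w<z_j}-z_j)=O(\ell_j).$$
These terms have a bounded sum, and the two remaining terms $e_0\circ f$ and
$e_{q-1}$ have bounded variation. The last assertion follows from
$\abs{\int u\,De}\leq\norm e\,\norm{Du}$. \qed

\section{The large sieve}

In this section and the next, $f_t$ is a monotone $C^r$ family. Integer
endpoints play no role: functions on $S^1$ are identified with periodic
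functions on $\R$.

\begin{proposition}\label{p-sieve}
Any parameter $t_0$ has a compact interval neighbourhood $W$ with the following
property. Let $b\geq1$ and $T>0$. Let $t_1,\dots,t_N\in W$ be such that any
interval of length $1/T$ contains at most $b$ of them. Let $e_1,\dots,e_N$ be
real Lipschitz functions on $S^1$ with
$$\norm{e_i}\leq b,\qquad\int\abs{D(e_i\circ f_{t_i}-e_i)}\leq b,\qquad
\int\abs{De_i}^2\leq bT.$$
Then for any real $C^1$ function $u$ on $W\times S^1$,
$$\sum_i\Bigl|\int u(t_i,x)De_i(x)\,dx\Bigr|^2\leq
CT\log(2N)\,\norm u\,(\norm u+\norm{\nabla u}),$$
where $C$ depends only on the family, $W$ and $b$.
\end{proposition}

The source of the orthogonality is the Stokes formula (\ref{e-stokes}) below.
It is akin to the formula of \cite{DGK}, which expresses the increment of the
rotation number by the invariant measures at two parameters. The passage from
almost orthogonality to the stated inequality uses standard devices of the
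classical large sieve, namely duality and Gallagher's lemma (\cite{Mo}).

\medskip
{\sc Proof}. Let $W=[t_0-w,t_0+w]$, with $w$ to be chosen. For $(z,y)$ in the
annulus $S^1\times[0,1]$, define $x=x(t,z,y)$ by
$$z=(1-y)f_{t_0}(x)+yf_t(x),$$
and put $\sigma(t)=\sigma(t,z,y)=(f_t-f_{t_0})(x)$. Let
$H_i(z,y)=e_i(x(t_i,z,y))$ and $V_i=\partial_zH_i$. Then
$$\partial_yH_i=-\sigma(t_i)V_i,\qquad\iint V_i^2\leq CT.$$
On the boundary $y=0$ we have $H_i=e_i\circ f_{t_0}^{-1}$, and on $y=1$ we have
$H_i=\tilde e_i:=e_i\circ f_{t_i}^{-1}$. By the Stokes theorem applied to
$dH_i\wedge dH_j$,
\begin{equation}\label{e-stokes}
\Bigl|\iint(\sigma(t_i)-\sigma(t_j))V_iV_j\Bigr|
=\Bigl|\int\tilde e_i\,d\tilde e_j-\int e_i\,de_j\Bigr|\leq2b^2.
\end{equation}
The inequality holds because the difference equals
$\int\tilde e_i\,d(\tilde e_j-e_j)-\int e_j\,d(\tilde e_i-e_i)$.

Let $\kappa(t,t')=(\sigma(t)-\sigma(t'))/(t-t')$, extended continuously to
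$t=t'$. It follows that
$$\Bigl|\iint\kappa(t_i,t_j)V_iV_j\Bigr|\leq C\min\{T,\abs{t_i-t_j}^{-1}\}.$$
By the spacing of the $t_i$, the sum of the right side over $j$ is at most
$CT\log(2N)$. Hence for any real vector $(c_i)$ of norm $1$,
\begin{equation}\label{e-schur}
\Bigl|\sum_{i,j}c_ic_j\iint\kappa(t_i,t_j)V_iV_j\Bigr|\leq CT\log(2N).
\end{equation}

We have to remove the weight $\kappa$. The function $\sigma$ is $C^r$ in $t$,
uniformly in $(z,y)$, and vanishes at $t_0$. Its derivative $Y$ at $t_0$ is
bounded below by a constant $c_0>0$, by the monotonicity. Write
$t=t_0+w\tau$. Multiply $\sigma-(t-t_0)Y$ by a fixed cutoff function of $\tau$
which is $1$ on $[-1,1]$ and is supported in $(-2,2)$. The product has $C^r$
norm $O(w^2)$ in $\tau$. So its Fourier coefficients on $[-\pi,\pi]$ are
$O(w^2(1+\abs l)^{-r})$, $l\in\Z$. Taking the divided difference term by term,
$$\kappa(t,t')=Y+\sum_lb_l(z,y)\int_0^1e^{\sqrt{-1}\,l\xi\tau}
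e^{\sqrt{-1}\,l(1-\xi)\tau'}d\xi,\qquad\sum_l\norm{b_l}\leq C_0w.$$
The series converges because $r>2$, and $C_0$ is independent of $w$ and $b$.

Let $B$ be the largest eigenvalue of the Gram matrix of the $V_i$, and $(c_i)$
a real unit eigenvector. Each integrand above is a product of unimodular
functions of $t$ and of $t'$. So by the Schwarz inequality the series
contributes at most $C_0wB$ to the sum in (\ref{e-schur}). Thus
$$c_0B\leq\iint Y\Bigl(\sum c_iV_i\Bigr)^2\leq CT\log(2N)+C_0wB.$$
Choosing $w\leq c_0/2C_0$, we get $B\leq CT\log(2N)$. By duality,
$\sum_i\abs{\iint GV_i}^2\leq B\iint G^2$ for any real function $G$ on the
annulus.

Finally let $G_t(z,y)=u(t,x(t,z,y))$ and $\psi_i(t)=\iint G_tV_i$. A change of
variable on each circle $y=\text{const}$ shows that
$\psi_i(t_i)=\int u(t_i,\cdot)De_i$. We have $\norm{G_t}\leq\norm u$ and
$\norm{\partial_tG_t}\leq C\norm{\nabla u}$. Now sum the inequalities
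$$\psi_i(t_i)^2\leq\frac1{2w}\int_W\psi_i^2+2\int_W\abs{\psi_i\psi_i'}$$
over $i$, and apply the Schwarz inequality. \qed

\medskip
We also need the scale of the parameter. Estimates of the type (ii) below are
the basis of \cite{G} and \cite{M2}. The objects of Sect.\ 2 now refer to
$f_t$, and the constants are uniform in $t$ near $W$.

\begin{lemma}\label{l-par}
Let $t\in W$, $\rho(t)\notin\Q$, and let $n$ be large.

{\rm (i)} If $\abs{t'-t}\leq c/T_n$, then
$\abs{\rho(t')-\rho(t)}\leq q_n^{-2}$.

{\rm (ii)} If $a_{n+1}\geq C$, then $t$ is within distance $C/(a_{n+1}T_n)$ of
an endpoint of the interval $\rho^{-1}(p_n/q_n)$.
\end{lemma}

{\sc Proof}. Let $x_j=f_t^j(x)$ and $d_j=f_{t'}^j(x)-x_j$. As long as
$\abs{d_j}\leq m(x_j)$, we have
$$d_{j+1}=Df_t(x_j)\,e^{O(m(x_j))}d_j+c_j(t'-t),\qquad c_j\asymp1.$$
By (\ref{e-den}), (\ref{e-T}) and induction, if $\abs{t'-t}\leq c/T_n$ then
$d_j$ has the sign of $t'-t$ and
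$$\abs{d_j}\asymp\abs{t'-t}\,m(x_j)\sum_{i=1}^j\frac1{m(x_i)}
\leq C\abs{t'-t}T_n\,m(x_j),\qquad j\leq q.$$
For $c$ small we get $f^q_{t'}(x)\in J(f^q_t(x))$ for all $x$. Conjugating by
$h_t$, we find $q\abs{\rho(t')-\rho(t)}\leq\beta_{n-1}$, which is (i).

For (ii), take $x$ with $R(x)=\beta_n/\beta_{n-1}<1/a_{n+1}$. Since
$\abs{d_q}\asymp\abs{t'-t}T_n\,m(x)$, there is $t'$ within $C/(a_{n+1}T_n)$ of
$t$ such that $f^q_{t'}(x)=x+p_n$. \qed

\section{Proof of Theorem \ref{t1}}

It suffices to treat $E\cap W$, with $W$ as in Proposition \ref{p-sieve}. Put
$$\omega=r-3/2,\qquad s_0=\frac2{2+\omega}=\frac4{2r+1}.$$
Take $s\in(s_0,1)$ and $\gamma\in(0,r-2)$, and put $\xi=1+\omega-1/s>0$. We take
$s$ and $\gamma$ so near to $s_0$ and $r-2$ that

\smallskip
(A) $\xi/(1+\gamma)+\omega-\gamma<1$,

\smallskip
(B) $s\omega<(1+\gamma)(1-s/2)$.

\smallskip\noindent
This is possible, since in the limit (A) reads $\omega<r-1$ and (B) reads
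$2\omega<(\omega+1/2)(\omega+1)$. Then fix $0<\eta\leq\delta/2$ such that

\smallskip
(C) $\eta<s-s_0$ and $(1-\eta)(r-2)\geq\gamma+\eta$.

\smallskip\noindent
By Lemma \ref{l-pair}, $\varepsilon_n\leq CM_{n-1}^{\gamma+\eta}$. We shall show
that the $s$-dimensional Hausdorff measure $\mathcal H^s(E\cap W)$ is zero.

The large sieve will bound $\varepsilon_n$ in terms of $M_{n-1}$, which can be
much larger than $1/q_n$. The discrepancy is measured by
$$\Delta_n=\norm{X_{n-1}}=M_{n-1}/\beta_{n-1}\geq1.$$
The next two lemmata show that few fractions have a large $\Delta_n$.

\begin{lemma}\label{l-count}
For a word $w$, let $P(w)$ be the product of those letters which are at least
$L$. If $L$ is large, then $\sum_wP(w)q(w)^{-2-\eta}<\infty$.
\end{lemma}

{\sc Proof}. The sum $Z$ of $q(w)^{-2-\eta}$ over all words, including the empty
one, is finite, because a fraction has at most two expansions. Cut $w$ at the
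letters which are at least $L$. By 2.1, our sum is at most
$\sum_{j\geq0}Z^{j+1}(\sum_{a\geq L}a^{-1-\eta})^j$. \qed

\medskip
Fix such an $L$, larger than the constant of Lemma \ref{l-par} (ii), and write
$P_n=P(a_1,\dots,a_n)$. Let $E_0$ be the set of the $t\in W$ with
$\rho(t)\notin\Q$ such that for infinitely many $n$
$$a_{n+1}\geq L\quad\text{and}\quad(q_n^2a_{n+1})^{-s}\leq P_nq_n^{-2-\eta}.$$
By Lemma \ref{l-par} (ii) and (\ref{e-T}), such a $t$ is within
$C(P_nq_n^{-2-\eta})^{1/s}$ of an endpoint of $\rho^{-1}(p_n/q_n)$ for
infinitely many $n$. Since $a_0$ takes finitely many values, Lemma
\ref{l-count} gives $\mathcal H^s(E_0)=0$.

\begin{lemma}\label{l-dist}
If $t\in W\setminus E_0$ and $\rho(t)\notin\Q$, then
$\Delta_n^{1+\gamma}/P_n$ is bounded.
\end{lemma}

{\sc Proof}. In this proof the constants may depend on $t$. Call $n$ {\em big}
if $a_{n+1}>M_{n-1}^{-\gamma}$. If $n$ is not big, Lemma \ref{l-step} gives
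$\Delta_{n+1}\leq\Delta_n(1+CM_{n-1}^\eta)$, and the product of all these
factors converges. So we may assume that there are infinitely many big indices.
Discarding finitely many, list them as $n_1<n_2<\cdots$, and put
$$N_i=1/M_{n_i-1},\qquad b_i=a_{n_i+1}\geq L,\qquad
\Delta_i^*=\max\{\Delta_n\mid n_i<n\leq n_{i+1}\}.$$
Lemma \ref{l-step} at the index $n_i$ gives
\begin{equation}\label{e-rec}
\Delta^*_i\leq C\Delta^*_{i-1}b_iN_i^{-\gamma},\qquad
N_{i+1}\geq1/M_{n_i}\geq cN_i^{1+\gamma}.
\end{equation}
Let $\Pi_i=b_1\cdots b_i$. Then $P_n\geq\Pi_i$ for $n>n_i$. By (\ref{e-rec}),
$\Pi_i/\Delta_i^*\geq cN_i^\gamma\,\Pi_{i-1}/\Delta^*_{i-1}$. So this ratio
eventually increases to infinity, and for $i$ large
\begin{equation}\label{e-Pi}
\Pi_i\geq N_i^\gamma\Delta_i^*.
\end{equation}

By (C), $2+\eta\leq s(2+\omega)$. Since $t\notin E_0$, it follows that
$b_i\leq q_{n_i}^\omega P_{n_i}^{-1/s}$ for $i$ large. Here
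$q_{n_i}\leq\Delta^*_{i-1}N_i$ and $P_{n_i}\geq\Delta^*_{i-1}$. Substituting in
(\ref{e-rec}),
$$\Delta_i^*\leq C(\Delta^*_{i-1})^\xi N_i^{\omega-\gamma}.$$
Hence $x_i=\log\Delta_i^*/\log N_i$ satisfies
$$x_i\leq\Bigl(\frac\xi{1+\gamma}+o(1)\Bigr)x_{i-1}+\omega-\gamma+o(1).$$
By (A), $\limsup x_i<1$. Thus $\Delta_i^*\leq N_i$ for $i$ large, and
(\ref{e-Pi}) gives $\Pi_i\geq(\Delta^*_i)^{1+\gamma}$. \qed

\medskip
For a positive integer $j$, let $E_j$ be the set of the $t\in E\cap W$ such that
$\Delta_n^{1+\gamma}\leq jP_n$ for all $n\geq1$. It remains to show that
$\mathcal H^s(E_j)=0$. We let the constants depend on $j$.

Let $t\in E_j$. By Lemma \ref{l-step}, $\sum a_{n+1}\varepsilon_n=\infty$, and
so $a_{n+1}\varepsilon_n\geq M_{n-1}^\eta$ for infinitely many $n$. For these
$n$ we have $a_{n+1}\geq cM_{n-1}^{-\gamma}\to\infty$. Since
$M_{n-1}\geq1/2q_n$, Lemma \ref{l-par} (ii) shows the following.

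\smallskip
(D) For infinitely many $n$, the point $t$ is within
$Cq_n^\eta\varepsilon_n/T_n$ of an endpoint of $\rho^{-1}(p_n/q_n)$.

\smallskip
Let $Q,\Delta,T$ be integral powers of $2$. Consider the pairs $(t,n)$ with
$t\in E_j$, $n$ large, and
$$Q\leq q_n<2Q,\qquad\Delta\leq\Delta_n<2\Delta,\qquad T\leq T_n<2T.$$
If there are any, then $1\leq\Delta\leq4Q$ and $T\geq cQ^2$. Let $N$ be the
number of the distinct fractions $p_n/q_n$ which arise from these pairs. We have
$N\leq CQ^2$, and by Lemma \ref{l-count}
\begin{equation}\label{e-N}
N\leq CQ^{2+\eta}\Delta^{-1-\gamma}.
\end{equation}
For the $i$-th fraction choose a pair $(t_i,n)$ whose $\varepsilon_n$ is at
least half of the supremum over all the pairs giving that fraction. Call this
value $\varepsilon^{(i)}$.

The fractions are $(2Q)^{-2}$-separated, and the $i$-th one is within $Q^{-2}$
of $\rho(t_i)$. So by Lemma \ref{l-par} (i), an interval of length $1/T$
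contains a bounded number of the $t_i$. Apply Lemma \ref{l-pair} to each chosen
pair, with the common value $K=(Q/\Delta)^{1-\eta}$. Let $u(t,\cdot)$ be the
function $u_K$ of $f_t$. Since $\partial_t\log Df_t$ is uniformly $C^{r-2}$, we
have $\norm u\leq CK^{1-r}$ and $\norm{\nabla u}\leq CK^{2-r}$. Now Proposition
\ref{p-sieve} and (\ref{e-pair}) give
$$\sum_i(\varepsilon^{(i)})^2\leq CT\log(2Q)K^{3-2r}
+CN(\Delta/Q)^2K^{4-2r}\leq CT\log(2Q)K^{-2\omega}.$$
By the H\"older inequality and (\ref{e-N}),
\begin{align*}
\sum_i\Bigl(\frac{Q^\eta\varepsilon^{(i)}}T\Bigr)^s
&\leq CQ^{s\eta}T^{-s/2}\log(2Q)K^{-s\omega}N^{1-s/2}\\
&\leq CT^{-s/2}\log(2Q)\,Q^{2-s-s\omega+(2+\omega)\eta}\,
\Delta^{s\omega-(1+\gamma)(1-s/2)}.
\end{align*}
The exponent of $\Delta$ is negative by (B). Summing over $\Delta$ and over
$T\geq cQ^2$, we get at most
$$C\log(2Q)\,Q^{2-(s-\eta)(2+\omega)}.$$
By (C) this is summable over the powers $Q$ of $2$. On the other hand, by (D)
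each point of $E_j$ lies in infinitely many of the intervals of radius
$CQ^\eta\varepsilon^{(i)}/T$ centered at the endpoints of the corresponding
$\rho^{-1}(p_n/q_n)$. Therefore $\mathcal H^s(E_j)=0$. Letting $s\to s_0$, we
obtain Theorem \ref{t1}. \qed

\section{Good words}

From now on we consider the families $f+t$. We keep the notation
$\omega=r-3/2$, and $\abs\cdot$ also denotes the Lebesgue measure.

\begin{definition}\label{d-good}
A word $w$ of length $n$, with $q=q(w)$, is {\em good} for $f\in F^r$ if there
is an integer $A=A(w)$, $1\leq A\leq q^\omega(\log q)^2$, with the following
property. Whenever $\rho(f+t)$ is irrational and lies in $[wa]$ with
$A\leq a<2A$, the map $f+t$ satisfies:

\smallskip
(\ref{d-good}.a) $a\,\norm{\log D(f+t)^q}\leq(\log q)^{9/10}$.

\smallskip
(\ref{d-good}.b) $\abs{\{x\in S^1\mid X_n(x)\geq2X_{n-1}(x)\}}\geq1/10$.
\end{definition}

Let $\Omega_L$ be the compact set of the irrational numbers in $(0,1)$ all of
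whose partial quotients are at most $L$. Let $\nu$ be a probability measure on
$\Omega_L$. This section is devoted to the following proposition.

\begin{proposition}\label{p-good}
Let $w$ be a word and $k\geq1$. For any $f$ in an open dense subset of $F_0^r$
there is a finite set $\UU$ of words, of length at least $k$ and with letters
at most $L$, such that the intervals $[u]$, $u\in\UU$, are disjoint,
$\sum_{u\in\UU}\nu[u]\geq1/2$, and every $wu$ is good for $f$.
\end{proposition}

{\sc Proof}. Fix $f\in F^\infty$. We shall find, arbitrarily near to $f$, an
open set of maps with this property. The constants may depend on $f$, $w$ and
$L$.

\smallskip
{\em The unperturbed orbits.} Let $u$ be a long word with letters at most $L$,
let $n$ be the length of $wu$, and $q=q(wu)$, $p=p_n$. Choose $f_*=f+t_*$ with
rotation number $[0;w,u,b,1,1,\dots]$, where $b\geq q^{2r}$. The notations $m$,
$\ell$ and $\theta$ refer to $f_*$, and $x_j=f_*^j(x)$.

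For any fixed index $i$ we have $X_i\asymp1$, since a bounded number of iterates
of an interval of length comparable to $m_i(x)$ cover the circle. The letters
of $wu$ are bounded, so Lemmata \ref{l-step} and \ref{l-pair} give
$X_{n-1}\asymp1$. Hence
$$m\asymp1/q,\qquad Df_*^j\asymp1\quad(j\leq q).$$
The same lemmata, with $r$ replaced by a large number, give
$\norm{m_n}\leq Cq^{-2r-1}$. Also $\norm{D^2f_*^q}\leq Cq$ by Lemma
\ref{l-yoc}. By interpolation,
\begin{equation}\label{e-base}
f_*^q(x)-x-p=O(q^{-2r-1}),\qquad Df_*^q=1+O(q^{-r}).
\end{equation}

For a large integer $K$, let $\UU_K$ be the set of the words $u$ with letters at
most $L$ which satisfy $q(wu)\geq c_1K$ while none of their proper prefixes
does. The intervals $[u]$ are disjoint and cover $\Omega_L$, and $q\asymp K$.
Fix $c_1$ so small that $m\geq50/K$ for all $u\in\UU_K$. Put
$$\Lambda=\log K,\quad\lambda=K^{-r}/\Lambda,\quad\sigma=\lambda K^{3/2},\quad
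\zeta=\sigma\Lambda^{3/5},\quad A=\lceil\Lambda^{1/4}/\sigma\rceil.$$
Then $A\asymp K^\omega\Lambda^{5/4}$, so $A\leq q^\omega(\log q)^2$ for $K$
large.

\smallskip
{\em A random perturbation.} Let $\chi\geq0$ be a smooth function supported in
$(-1,1)$ and equal to $1$ on $[-1/2,1/2]$. Let $\xi_i$, $i\in\Z/K\Z$, be
independent uniform random signs, and
$$g(x)=\lambda\sum_{i\in\Z}\xi_i\,\chi(Kx-i).$$
The $C^r$ norm of $g$ is $O(1/\Lambda)$. For $u\in\UU_K$ and $j\leq q$ put
$$Z_j(x)=\sum_{i<j}\frac{g(x_i)}{Df_*^{i+1}(x)},\qquad
Y(x)=\sum_{i<q}\frac{Dg(x_i)}{Df(x_i)}.$$
We claim that the following hold with probability $1-o(1)$ as $K\to\infty$,
uniformly in $u$.

\smallskip
(E) $\norm{Z_j}\leq C\sigma\sqrt\Lambda/K$ for $j\leq q$, and
$\norm Y\leq C\sigma\sqrt\Lambda$.

\smallskip
(F) For any $z\in\R$,
$\abs{\{x\in[0,\ell/2]\mid\abs{Z_q(x)-z}\leq4\ell/A\}}\leq\ell/4$.

\smallskip
The support of each bump contains at most one of the points $x_i$, $i<q$. So
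$Z_j(x)$ and $Y(x)$ are linear combinations of the $K$ signs, with coefficients
$O(\lambda)$ and $O(\lambda K)$ respectively. Their Lipschitz constants in $x$
are bounded by a power of $K$. Hoeffding's inequality, applied at the points of
a net whose mesh is a negative power of $K$, gives (E).

For (F), let $x,x'\in[0,\ell/2]$ with $\abs{x-x'}\geq\ell/16$. By 2.2 and
(\ref{e-aff}), the $2q$ points $x_i,x'_i$, $i<q$, are at mutual distance at
least $\min m/20>2/K$. So in $Z_q(x)-Z_q(x')$ at least $q$ signs have a
coefficient of modulus at least $c\lambda$. By the Littlewood--Offord--Erd\H os
inequality \cite{E}, such a sum lies in a given interval of length $c\lambda$
with probability $O(q^{-1/2})$. Since
$\ell/A\asymp\lambda\sqrt K\Lambda^{-1/4}$, the event
$\abs{Z_q(x)-Z_q(x')}\leq8\ell/A$ has probability $O(\Lambda^{-1/4})$. If (F)
fails, this event occurs for a set of such pairs $(x,x')$ of area at least
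$\ell^2/32$. By the Fubini theorem and the Markov inequality, (F) fails with
probability $O(\Lambda^{-1/4})$. This proves the claim.

Averaging over $u$ with the weights $\nu[u]$, we find a choice of signs and a
subset $\UU\subset\UU_K$ of total weight at least $1/2$ on which (E) and (F)
hold. We fix these signs and $u\in\UU$, and show that $wu$ is good for $f+g$.

\smallskip
{\em The perturbed orbits.} Let $\tilde f=f_*+g+\tau$ with
$\abs\tau\leq\zeta K^{-2}$. Put $y_j=(\tilde f^j(x)-x_j)/Df_*^j(x)$. Then
$$y_{j+1}-y_j=\frac{g(x_j)+\tau}{Df_*^{j+1}(x)}+O(\lambda K\abs{y_j}+y_j^2).$$
We have $\lambda K^2\leq K^{2-r}$ and $\zeta\leq K^{-\omega}$. By (E) and
induction on $j$,
\begin{equation}\label{e-y}
\abs{y_j}\leq C\zeta/K,\qquad j\leq q,
\end{equation}
and the sum of the error terms is $O(\sigma K^{-1-c})$ for some $c>0$. Together
with (\ref{e-base}) this gives
\begin{equation}\label{e-disp}
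\tilde f^q(x)-x-p=Z_q(x)+\tau U(x)+O(\sigma K^{-1-c}),
\end{equation}
where $U=\sum_{i=1}^q1/Df_*^i\asymp K$. Likewise, by (\ref{e-y}) and
$\norm{D^2g}\leq C$,
\begin{equation}\label{e-der}
\log D\tilde f^q=\log Df_*^q+Y+O(\zeta+K\norm{Dg}^2)=O(\zeta).
\end{equation}

For $\tau=\pm\zeta K^{-2}$, (\ref{e-disp}) and (E) show that
$\pm(\rho(\tilde f)-p/q)\geq c\zeta K^{-2}$. This is larger than $1/(Aq^2)$. By
the monotonicity of the rotation number, any map $f+g+t$ with rotation number in
$[wua]$, $A\leq a<2A$, is therefore one of our $\tilde f$. Consider such a map
with irrational rotation number, and mark the associated objects with a tilde.
By (\ref{e-der}),
$$a\,\norm{\log D\tilde f^q}\leq C\Lambda^{17/20},$$
which gives (\ref{d-good}.a).

By (\ref{e-aff}), $U=U(0)(1+O(\theta))$ on $[0,\ell/2]$. So on this interval we
may replace $U(x)$ by $U(0)$ in (\ref{e-disp}), after decreasing $c$. The error
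term there is $o(\ell/A)$. By (F), $\tilde m_n\geq3\ell/A$ on a set
$G\subset[0,\ell/2]$ of measure at least $\ell/4$. By (\ref{e-y}),
$\tilde m=m(1+o(1))$. Hence
$$\tilde X_n/\tilde X_{n-1}\geq A\tilde R\geq3-o(1)\quad\text{on }G.$$
Now apply (\ref{e-aff}) to $\tilde f$, whose $C^r$ norm is bounded independently
of $K$. We get $\tilde X_n\geq2\tilde X_{n-1}$ on the sets $\tilde f^jG$,
$0\leq j<q$. These sets are disjoint, and each fills a proportion at least
$1/8-o(1)$ of $\tilde f^j\tilde J(0)$. The latter arcs cover $S^1$, which proves
(\ref{d-good}.b).

Finally, the estimates (\ref{e-y}), (\ref{e-disp}) and (\ref{e-der}) concern
finitely many iterates and a compact range of $\tau$. They remain true, with
larger constants, if $f+g$ is replaced by any map sufficiently near to it in
$F_0^r$. Apart from the results of Sect.\ 2, they are all that we used about
$\tilde f$. Since $f+g\to f$ as $K\to\infty$, the proof is complete. \qed

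\section{Proof of Theorem \ref{t2}}

By V. Jarn\'\i k \cite{J}, $\dim_H\Omega_L\to1$ as $L\to\infty$. For each
rational $d\in(0,1)$, the Frostman lemma therefore provides $L$ and a probability
measure $\nu$ on $\Omega_L$ such that $\nu(B)\leq C\abs B^d$ for any interval
$B$. Our residual set is the intersection of the open dense sets of Proposition
\ref{p-good} over all $d$, $w$ and $k$. Let $f$ belong to it.

Suppose that $\rho$ is not constant on $W$. After translating $W$ by an integer,
$\rho(W)$ contains some $[w_0]$. Fix $0<s<s_0$, and then $d$ and $\eta>0$ such
that
\begin{equation}\label{e-s}
s<d,\qquad s(2+\omega)<2d-2\eta.
\end{equation}
By Theorem \ref{t1}, it suffices to show that $\dim_H(S\cap W)\geq s$.

For each word $w$ choose a set $\UU(w)$ as in Proposition \ref{p-good}. By 2.1 we
have $\nu[u]\leq Cq(u)^{-2d}$. So, taking $k$ large, we may assume that
$$2\nu[u]\leq q(wu)^{-2d+\eta},\qquad q(wu)\geq2q(w)^2\qquad(u\in\UU(w)).$$
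Define generations of good words by $\GG_1=\{w_0u\mid u\in\UU(w_0)\}$ and
$$\GG_{i+1}=\{vau\mid v\in\GG_i,\ A(v)\leq a<2A(v),\ u\in\UU(va)\}.$$
Let $\Omega\subset[w_0]$ be the set of the irrational numbers whose expansion has
a prefix in every $\GG_i$.

\begin{lemma}\label{l-dim}
We have $\dim_H\Omega\geq s$.
\end{lemma}

{\sc Proof}. Define a probability measure $\lambda$ on $\Omega$ as follows. The
mass of $[v]$, $v\in\GG_i$, is divided equally among the intervals $[va]$. The
mass of $[w]$, where $w=va$ or $w=w_0$, is divided among the $[wu]$,
$u\in\UU(w)$, in proportion to $\nu[u]$. Then $\lambda[v]\leq q(v)^{-2d+\eta}$
for $v\in\GG_i$.

For $v\in\GG_i$, with $q=q(v)$ and $A=A(v)$, let $\lambda_v$ be $\lambda[v]/A$
times the sum over $A\leq a<2A$ of the images of $\nu$ by the maps prefixing
$va$. Let $\lambda_{w_0}$ be the image of $\nu$ by the map prefixing $w_0$. If
$v'$ is a word of the next generation which extends $v$ (or $w_0$), then
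$\lambda[v']\leq2\lambda_v[v']$.

The intervals $[va]$ have length comparable to $(qA)^{-2}$. Distinguishing
whether an interval $B$ is longer or shorter than that, we find
$$\lambda_v(B)\leq C\lambda[v]\min\{1,q^2A\abs B\}^d.$$
By (\ref{e-s}) and $A\leq q^\omega(\log q)^2$, it follows that
$$\lambda_v(B)\leq Cq^{-2d+\eta}(q^2A\abs B)^s\leq Cq^{-\eta}\abs B^s
\leq C2^{-i\eta}\abs B^s.$$
Also $\lambda_{w_0}(B)\leq C\abs B^s$.

Let $B$ be an open interval. For a point of $B\cap\Omega$, consider its first
prefix $v'$ in $\bigcup\GG_i$ with $[v']\subset B$. The preceding word $v$ is
either $w_0$, or else $[v]$ contains an endpoint of $B$. There are at most two
words of the latter kind in each generation. Hence
$$\lambda(B)\leq C\sum_{i\geq0}2^{-i\eta}\abs B^s\leq C\abs B^s,$$
and the mass distribution principle applies. \qed

\begin{lemma}\label{l-sing}
If $\rho(t)\in\Omega$, then $\mu_t$ is singular.
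\end{lemma}

{\sc Proof}. Otherwise the set where $h_t$ has a finite positive derivative has
positive measure. This set is invariant, and a $C^2$ diffeomorphism with
irrational rotation number is ergodic for the Lebesgue measure (\cite{H2},
Chapt.\ VII). So it has full measure. On it we have $X_n\to1/Dh_t$, and thus
$X_n/X_{n-1}\to1$ almost everywhere. But (\ref{d-good}.b) holds for infinitely
many $n$, a contradiction. \qed

\begin{lemma}\label{l-hol}
On $\rho^{-1}(\Omega)$, the function $\rho$ is H\"older continuous with any
exponent less than $1$.
\end{lemma}

{\sc Proof}. Let $\rho(t)\in\Omega$. Any $0\leq j<q_{N+1}$ can be written as
$\sum_{n\leq N}j_nq_n$ with $0\leq j_n\leq a_{n+1}$. Therefore
$$\norm{\log Df_t^j}\leq\sum_{n\leq N}a_{n+1}\norm{\log Df_t^{q_n}}.$$
If $n$ is the length of a prefix in some $\GG_i$, we use (\ref{d-good}.a). Along
these indices $\log q_n$ at least doubles at each step. For the other $n$, the
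letter $a_{n+1}$ is bounded and we use Lemma \ref{l-yoc}. The sum is thus at
most $C+C(\log q_N)^{9/10}$, uniformly in $t$.

Let $B$ be an arc with $z=\mu_t(B)$ small, and take $N$ with
$2\beta_N\leq z<2\beta_{N-1}$, so that $q_N<2/z$. The arcs $f_t^jB$,
$0\leq j<q_{N+1}$, cover $S^1$. A subcover of multiplicity at most two has at
most $2/z$ members, since each has $\mu_t$-measure $z$. Comparing lengths,
$$1\leq(2/z)\,\abs B\exp\bigl(C+C(\log(2/z))^{9/10}\bigr).$$
So $h_t$ is H\"older with any exponent less than $1$, uniformly in $t$. Finally,
conjugating $f_{t'}=f_t+(t'-t)$ by $h_t$, we get
$$\abs{\rho(t')-\rho(t)}\leq\sup_x\abs{h_t(x+t'-t)-h_t(x)},$$
which proves the lemma. \qed

\medskip
By Lemma \ref{l-sing}, $S\cap W$ contains $W\cap\rho^{-1}(\Omega)$, and $\rho$
maps this set onto $\Omega$. By Lemmata \ref{l-hol} and \ref{l-dim}, its
Hausdorff dimension is at least $\dim_H\Omega\geq s$. As $s<s_0$ was arbitrary,
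Theorem \ref{t2} follows. \qed

\end{document}
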